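\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sE}{{\mathcal E}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\SH}{{\mathcal{SH}}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\kw}{\mathrm{kw}}
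\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\eps}{\epsilon}
\newcommand{\fm}[1]{\langle #1\rangle}

\begin{document}

\title{The slice filtration in higher stems and the fundamental ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levine identified the slice filtration on the zeroth stem of the motivic sphere spectrum with the $I$-adic filtration. We extend this to all stems. In characteristic not two, the filtration on the $a$th stem is given by an explicit formula in the powers of $I$, from index $3a/2+O(\log a)$ on. For every smooth projective variety the filtration is $\eta$-adic beyond index $3a/2$, and this bound is sharp. It need not be separated: Voevodsky's convergence conjecture fails for a rational threefold over a field containing $\C$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $k$ be a perfect field and $\mS_k\in\SH(k)$ the motivic sphere spectrum. For $\sE\in\SH(k)$, Voevodsky's slice tower \cite{VoevOpen} filters the homotopy sheaf $\Pi_{a,p}\sE:=\pi_{a+p,p}\sE$ by the subsheaves
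\[
F^n_\Tate\Pi_{a,p}\sE:=\operatorname{im}(\Pi_{a,p}f_n\sE\to\Pi_{a,p}\sE).
\]
We call $a$ the \emph{stem}. Morel showed that $\Pi_{0,p}\mS_k=\underline K^{MW}_{-p}$. Levine \cite[theorem 1]{LevineGW} proved that, for $F$ perfect of characteristic $\neq2$,
\begin{equation}\label{eqn:Levine}
F^n_\Tate\Pi_{0,p}\mS_k(F)=K^{MW}_{-p}(F)\cdot I(F)^{\max(0,\min(n,n-p))},
\end{equation}
where $I(F)$ is the fundamental ideal. His formula for $\Sigma^q_{\G_m}\mS_k$ is obtained by shifting $n$ and $p$.

In a general stem the sheaf $\Pi_{a,p}\mS_k$ is unknown, but its localization at the Hopf map $\eta$ is known. Let $W=W(F)$ be the Witt ring, and put $I^j=W$ for $j\le0$. For $a\ge1$ define
\[
G^j_a(F):=\bigl(W\otimes\pi_a^s[\tfrac12]\bigr)\oplus
\begin{cases}(I^j+2^rW)/2^rW&\text{for }a=4m-1,\\
\{x\in I^j\mid 2^rx=0\}&\text{for }a=4m,\\
0&\text{otherwise.}\end{cases}
\]
Here $\pi^s_a$ is the classical stable stem, $r=v_2(8m)$, and $v_2$ is the $2$-adic valuation. Bachmann and Hopkins \cite{BH} proved that $\Pi_{a,p}\mS_k[\eta^{-1}](F)=G^0_a(F)$ if $\Char k\ne2$. Our main result carries Levine's theorem over to every stem.

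\begin{IntroThm}\label{thm:main}
Let $k$ be a perfect field, $F$ any field extension of $k$, and $p\in\Z$.

1. For $n\ge0$ we have $F^n_\Tate\Pi_{0,p}\mS_k=\eta^n\underline K^{MW}_{n-p}$. In particular, \eqref{eqn:Levine} holds for $F$.

2. Suppose that $\Char k\neq2$ and $a\ge1$. For $n>3a/2$, inverting $\eta$ gives a surjection
\[
F^n_\Tate\Pi_{a,p}\mS_k(F)\to G_a^{n-p}(F).
\]
It is an isomorphism for $n>3(a+1)/2+v_2(2a+2)$.
\end{IntroThm}

The bounds depend neither on $F$ nor on $p$. Part (1) says that the filtration on the zeroth stem is $\eta$-adic. In this form, the theorem extends to all smooth projective varieties.

\begin{IntroThm}\label{thm:eta}
Let $X$ be smooth and projective over a perfect field $k$, and let $\sE=\Sigma^\infty_TX_+$. For $a\ge0$, $p\in\Z$ and $n>3a/2$, we have the identity of sheaves
\[
F^{n+1}_\Tate\Pi_{a,p}\sE=\eta\cdot F^n_\Tate\Pi_{a,p-1}\sE.
\]
For $k=\C$, $X=\Spec\C$ and each $a\equiv1\bmod4$, the identity fails at $n=\lfloor3a/2\rfloor$, $p=n+1$.
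\end{IntroThm}

Levine combined \eqref{eqn:Levine} with the Arason--Pfister theorem $\bigcap_nI^n=0$ to obtain evidence for Voevodsky's conjecture \cite[conjecture 13]{VoevOpen}. This conjecture predicts in particular that the filtration on $\Pi_{a,p}\Sigma^\infty_TX_+$ is separated. Kriz observed that separatedness fails for odd Moore spectra over $\mathbb R$ \cite[\S10]{LevineGW}, but his example depends on an ordering of the field. The positive results of \cite{LevineConv, BEO} assume finite cohomological dimension, or finite virtual cohomological dimension. In view of theorem~\ref{thm:eta}, one might hope that the conjecture holds over all non-real fields. It does not.

\begin{IntroThm}\label{thm:counter}
There are a field $K\supset\C$ and a smooth rational curve $Z\subset(\P^1_K)^3$ such that the blow-up $X$ of $(\P^1_K)^3$ along $Z$ satisfies
\[
\bigcap_nF^n_\Tate\Pi_{1,p}\Sigma^\infty_TX_+(K)\neq0\quad\text{for all }p\ge4.
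\]
\end{IntroThm}

The main step is to construct a principal ideal of $W(K)$ that is not closed in the $I$-adic topology. We do this first in characteristic two. There a system of linear equations over the Witt ring can be encoded in a much smaller one, and we iterate the encoding infinitely often.

Several earlier results are close to ours. Theorem~\ref{thm:main}(1) is a quick consequence of Bachmann's work on effective spectra \cite{Bachmann}, and is included for completeness. R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite{RSO} identified slice completion with $\eta$-completion for cellular spectra of finite type. The method of \S\ref{sec:Cone}, which turns an Adams--Novikov vanishing line into a range of $\eta$-periodicity, comes from \cite{AM, GI, ORO}. Ormsby and R\"ondigs \cite{OR} studied the slice spectral sequence of $\mS_k[\eta^{-1}]$, and showed that it collapses at the second page in odd characteristic and in certain other cases. Theorem~\ref{thm:main}(2) concerns $\mS_k$ itself, and covers real fields and fields of infinite cohomological dimension. Our description of the Witt ring in characteristic two is that of Kato \cite{Kato}.

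In characteristic $\ell>0$, theorems~\ref{thm:main}(2) and \ref{thm:eta} use the Hopkins--Morel equivalence at $\ell$, from the recent preprint \cite{BH26}. Without it they hold after inverting $\ell$. Nothing else depends on that preprint.

Section~\ref{sec:Background} states the results that we quote. We estimate the connectedness of $f_n(\sE/\eta)$ in section~\ref{sec:Cone}, and compute the filtration for $\mS_k[\eta^{-1}]$ in section~\ref{sec:Periodic}. Sections~\ref{sec:CharTwo} and \ref{sec:Ideal} are purely algebraic and construct the non-closed ideal. The three theorems are proved in section~\ref{sec:Conclusion}, and section~\ref{sec:Epilog} records what is left open.

\section{Background and notation}\label{sec:Background}
The base field $k$ is perfect, and we regard $\SH(k)$ as a stable $\infty$-category. Sheaves are evaluated on field extensions of $k$ by taking colimits. We call $\sE$ \emph{$a$-connected} if $\Pi_{b,*}\sE=0$ for $b\le a$. Recall that $\Pi_{a,p}f_n\sE=\Pi_{a,p}\sE$ for $p\ge n$, and that $f_{n+1}\Sigma_{\G_m}=\Sigma_{\G_m}f_n$. We write $h$ for the hyperbolic plane. We use the following results.

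\smallskip
(A) The spectrum $\mS_k$ is $(-1)$-connected, and $\Pi_{0,p}\mS_k=\underline K^{MW}_{-p}$. A homotopy sheaf that vanishes on fields is zero \cite{MorelA1}. In characteristic $\ne2$ we have $K^{MW}_j(F)/h=I^j$, with $\eta$ acting by inclusion \cite{MorelWitt}.

\smallskip
(B) If $\Pi_{b,n}\sE=0$ for all $b\le a$, then $f_n\sE$ is $a$-connected \cite[proposition 4]{Bachmann}.

\smallskip
(C) We have $s_0\mS_k=H\Z$ \cite{LevineHC}. So for $A\in D(\Z)$ the mapping spectrum from $H\Z$ to $H\Z\otimes A$ is $A$. Hence $A\mapsto H\Z\otimes A$ is a fully faithful exact functor $D(\Z)\to\SH(k)$, and $\Pi_{*,0}$ recovers the homology of $A$.

\smallskip
(D) We have $\Pi_{0,*}\MGL=\Pi_{0,*}\mS_k/\eta$. The spectrum $f_q\MGL$ is $(q-1)$-connected, and the formal group law induces $s_q\MGL=\Sigma^{2q,q}H\Z\otimes MU_{2q}$. See \cite{Hoyois, Spitzweck}, and \cite[theorem 7.2]{BH26} for the Hopkins--Morel equivalence at the characteristic.

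\smallskip
(E) Suppose $\Char k\ne2$. Let $J=\mS_k[\eta^{-1}]$, let $\kw$ be connective Witt theory, and let $\bW$ be the cofiber of the Bott map $\beta:\Sigma^4\kw\to\kw$. Then $\Pi_{*,0}\kw(F)=W[\beta]$. By \cite{BH}, $\Pi_{a,0}J[\frac12](F)=W\otimes\pi^s_a[\frac12]$, and there is a $2$-local fiber sequence
\[
J\to\kw\xrightarrow{\varphi}\Sigma^4\kw,\qquad\varphi(\beta^m)=(9^m-1)\beta^{m-1}.
\]
Note that $v_2(9^m-1)=v_2(8m)$. By \cite[theorem 2.35]{RSO} and \cite{ARO} (see also \cite[\S2]{OR}),
\[
s_0J=\bigoplus_{i\ge0,\ i\ne1}\Sigma^iH\Z/2,\qquad s_0\kw=\bigoplus_{i\ge0}\Sigma^{2i}H\Z/2.
\]
By \cite[\S6]{Bachmann}, $\Pi_{0,-j}f_0\bW(F)=I^j$, and $\Pi_{a,*}f_0\bW=\Pi_{a,*}H\Z/2$ as homotopy modules for $a\neq0$.

\smallskip
(F) For any field $F$, the Witt ring of symmetric bilinear forms is the quotient of $\Z[F^\times/F^{\times2}]$ by the elements $1+\fm{-1}$ and $(1-\fm a)(1-\fm{1-a})$. The annihilator of an anisotropic Pfister form is generated by the elements $1-\fm a$, with $a$ a non-zero value of the form \cite[\S\S4, 6]{EKM}. If $\Char F\neq2$, then $I^j\cap2^rW=2^rI^{j-r}$ \cite{AE}.

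\section{Connectedness and the cone of $\eta$}\label{sec:Cone}
Let $C_q$ be the part of internal degree $2q$ of the normalized cobar complex of the $MU_*MU$-comodule $MU_*(\Sigma^{-2}\C\P^2)$. It is a complex of finitely generated free abelian groups, concentrated in degrees $0\le s\le q$. The following estimate is classical; compare \cite{AM}.

\begin{lem}\label{lem:Ext}
$H^s(C_q)=0$ for $q<3s-2$.
\end{lem}

\begin{proof}
By finite generation, it suffices to prove this for $C_q/\ell$, for each prime $\ell$. We may then replace $MU$ with $BP$. Filter by the powers of the ideal $(\ell,v_1,v_2,\ldots)$; this filtration is finite in each degree. The graded pieces compute
\[
\Ext^{s,2q}_{\mathcal P}\bigl(\F_\ell,\ V\otimes \tilde H_*(\Sigma^{-2}\C\P^2;\F_\ell)\bigr),\qquad\mathcal P=\F_\ell[t_1,t_2,\ldots],
\]
for comodules $V$ of finite type in non-negative degrees.

For $\ell=2$, $\mathcal P$ is the dual Steenrod algebra with degrees doubled. After halving degrees, the coefficients are dual to a module that is free over the exterior algebra on $Sq^1$. Adams' vanishing theorem \cite[theorem 2.1]{Adams} gives $\Ext^{s,t}=0$ for such a module if $t<3s-2$.

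For $\ell$ odd, we filter the coefficients by degree and reduce to $\F_\ell$. The May spectral sequence for $\mathcal P$ \cite[\S3.2]{Ravenel} has exterior generators $h_{i,j}$ with $(s,q)=(1,(\ell^i-1)\ell^j)$ and polynomial generators $b_{i,j}$ with $(s,q)=(2,(\ell^i-1)\ell^{j+1})$, for $i\ge1$, $j\ge0$. All have $q\ge3s$, except $h_{1,0}$ for $\ell=3$, which has $q=3s-1$.
\end{proof}

\begin{prop}\label{prop:Vanishing}
Let $\sE=\Sigma^\infty_TX_+$ with $X$ smooth and projective over $k$. Then $\Pi_{a,p}(\sE/\eta)=0$ for $p>3a/2+1$.
\end{prop}

\begin{proof}
We begin with $E:=\mS_k/\eta=\Sigma^{-2,-1}\Sigma^\infty_T\P^2$. Put
\[
E_N:=\Tot_N(E\wedge\MGL^{\wedge\bullet+1}).
\]
The fiber of $E\to E_N$ is $\bar M^{\wedge N+1}\wedge E$, where $\bar M$ is the fiber of $\mS_k\to\MGL$.

The homotopy sheaves of $E$ are killed by $\eta^2$. So the truncation $\tau_{\le a}E$ for the homotopy $t$-structure is a finite extension of shifts of homotopy modules $V$ killed by $\eta$. By (D), such a $V$ equals $\tau_{\le0}(\MGL\wedge V)$. It is therefore a retract of $\MGL\wedge V$, and $\bar M\wedge V\to V$ is zero. It follows that $\bar M^{\wedge N+1}\wedge\tau_{\le a}E\to\tau_{\le a}E$ is zero for some $N$. For this $N$, the map $\Pi_{a,p}E\to\Pi_{a,p}E_N$ is injective.

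Each $E\wedge\MGL^{\wedge s+1}$ is a sum of spectra $\Sigma^{2i,i}\MGL$. By (D), $f_qE_N$ is $(q-N-1)$-connected. Choose $N'>N+|a|$. Then $\Pi_{a,p}E$ injects into $\Pi_{a,p}(E_N/f_{N'}E_N)$. This injection factors through $\Pi_{a,p}(E_{N'}/f_{N'}E_{N'})$, so it suffices to show that $\Pi_{a,p}s_qE_{N'}=0$ for $0\le q<N'$.

By (C) and (D), $s_q(E\wedge\MGL^{\wedge\bullet+1})$ is $\Sigma^{2q,q}H\Z$ tensored with a cosimplicial abelian group. Its structure maps are given by the same formulas in the formal group law as in topology; compare \cite[\S2]{RSO}. Hence $s_qE_{N'}=\Sigma^{2q,q}H\Z\otimes C_q$ for $q<N'$. If $q<p$, then $\Pi_{a,p}$ vanishes on this slice. If $q\ge p$ and $H^s(C_q)\neq0$, then lemma~\ref{lem:Ext} gives $q-s\ge(2q-2)/3>a$. So in this case the slice is $a$-connected. This settles $X=\Spec k$.

In general, let $F/k$ be finitely generated. By Atiyah duality, $\Pi_{a,p}(\sE/\eta)(F)$ is the group of maps from $\Sigma^{a+p,p}\mathrm{Th}(-T_{X_F})$ to $E$. In the coniveau spectral sequence for this group, a point $x\in X_F$ of dimension $e$ contributes $\Pi_{a-e,p-e}E(F(x))$, by purity. This is zero, because $p-e>3(a-e)/2+1$. Now apply (A).
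\end{proof}

\begin{cor}\label{cor:Periodic}
For $\sE$ as above and every $p$, the map $\Pi_{a,p}f_n\sE\to\Pi_{a,p}f_n(\sE[\eta^{-1}])$ is surjective for $n>3a/2$ and bijective for $n>3(a+1)/2$.
\end{cor}

\begin{proof}
The cofiber $\sE'$ of $\sE\to\sE[\eta^{-1}]$ is a filtered colimit of extensions of the spectra $\Sigma_{\G_m}^{-i}\sE/\eta$, $i\ge1$. So $\Pi_{b,n}\sE'=0$ for $n>3b/2$. By (B), $f_n\sE'$ is $b$-connected for $n>3b/2$. Take $b=a$ and $b=a+1$.
\end{proof}

\begin{lem}\label{lem:EtaAdic}
Take $\sE\in\SH(k)$ with $\Pi_{b,n+1}(\sE/\eta)=0$ for all $b\le a$. Then $F^{n+1}_\Tate\Pi_{a,p}\sE=\eta\cdot F^n_\Tate\Pi_{a,p-1}\sE$ for all $p$.
\end{lem}

\begin{proof}
Applying $f_{n+1}$ to $\eta$ gives a triangle $\Sigma_{\G_m}f_n\sE\to f_{n+1}\sE\to f_{n+1}(\sE/\eta)$. The last term is $a$-connected by (B), so the first map is onto on $\Pi_{a,p}$.
\end{proof}

\section{The $\eta$-periodic sphere}\label{sec:Periodic}
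In this section $\Char k\neq2$, and we fix an extension $F$ of $k$. Suppose that $\eta$ is invertible on $\sE$, and put
\[
M_a^j(\sE):=\Pi_{a,-j}f_0\sE(F),\qquad M_a(\sE):=\bigoplus_jM^j_a(\sE).
\]
Then $M_a(\sE)$ is a graded $K^{MW}_*(F)$-module. We write $M_a(\sE)[\eta]$ for the kernel of $\eta$. The powers of $\eta$ give isomorphisms $\Sigma^n_{\G_m}f_0\sE\cong f_n\sE$. Under these,
\begin{equation}\label{eqn:Rees}
\Pi_{a,p}f_n\sE(F)=M_a^{n-p}(\sE),
\end{equation}
and $f_{n+1}\sE\to f_n\sE$ becomes multiplication by $\eta$. In particular $s_0\sE=f_0\sE/\eta$, and $M_a(\sE)[\eta]$ is the image of the boundary map from $\Pi_{a+1,*}s_0\sE(F)$.

In the next two lemmas everything is localized at $2$.

\begin{lem}\label{lem:Torsion}
The maps $M_a(J)[\eta]\to M_a(\kw)[\eta]\to M_a(\bW)[\eta]$ are surjective.
\end{lem}

\begin{proof}
It suffices to show that $s_0J\to s_0\kw$ and $s_0\kw\to s_0\bW$ have sections. By (C) and (E), all three slices come from $D(\Z)$. A map in $D(\Z)$ that is split surjective on homology has a section, so we examine $\Pi_{*,0}$.

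The groups $\Pi_{*,0}s_0\kw$ are $\Z/2$ in even degrees $\ge0$, and zero otherwise. The fiber sequence in (E) shows that $\Pi_{2i,0}s_0J=\Z/2$ injects into $\Pi_{2i,0}s_0\kw$. This handles the first map.

By (E), $M^1_0(\bW)=I$ and $M^1_1(\bW)=\Z/2$, and the other $M^1_b(\bW)$ vanish. Also $M^0_b(\bW)$ is $W$ for $b=0$ and zero otherwise. So $\Pi_{*,0}s_0\bW$ is $\Z/2$ in degrees $0$ and $2$, and zero otherwise. Since $s_0\Sigma^4\kw$ is $3$-connected, this handles the second map.
\end{proof}

\begin{lem}\label{lem:kw}
For $m\ge0$ we have $M_{4m}(\kw)=M_{4m}(\kw)[\eta]\oplus I^*\beta^m$, where $I^*=\bigoplus_jI^j$. For all other $a$, $M_a(\kw)$ is killed by $\eta$.
\end{lem}

\begin{proof}
We claim that $M_a(\kw)$ is generated by $M_a(\kw)[\eta]$ and $M^0_a(\kw)$. The corresponding statement for $\bW$ holds by (E). Consider the exact sequence
\[
M_{a-4}(\kw)\xrightarrow{\beta}M_a(\kw)\to M_a(\bW).
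\]
The second map is onto in degree $j=0$. It is also onto on the kernels of $\eta$, by lemma~\ref{lem:Torsion}. The claim follows by induction on $a$, starting from $M_a(\kw)=0$ for $a<0$.

Now $M^0_a(\kw)$ is $W\beta^m$ for $a=4m$, and zero otherwise. As $h\beta^m=0$, the submodule generated by $\beta^m$ is a quotient of $I^*$, by (A). The composition $I^j\to M^j_{4m}(\kw)\to W\beta^m$ is the inclusion. So this submodule is isomorphic to $I^*$, on which $\eta$ is injective.
\end{proof}

\begin{prop}\label{prop:Periodic}
Let $a\ge1$. The map $M^j_a(J)\to\Pi_{a,-j}J(F)$ has image $G^j_a(F)$. Its kernel is killed by $\eta^c$, where $c=v_2(2a+2)$.
\end{prop}

\begin{proof}
The spectrum $J[\frac12]$ is a summand of $\mS_k[\frac12]$, hence is effective. So the map is an isomorphism after inverting $2$, and we may localize at $2$. We have the exact sequence
\[
M_{a+1}(\kw)\xrightarrow{\varphi}M_{a-3}(\kw)\xrightarrow{\partial}M_a(J)\to M_a(\kw)\xrightarrow{\varphi}M_{a-4}(\kw).
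\]
By lemma~\ref{lem:Torsion}, each element of $M_a(\kw)[\eta]$ lifts to $M_a(J)[\eta]$, and so is killed by $\varphi$. By linearity, $\varphi$ maps $I^*\beta^m$ to $I^*\beta^{m-1}$ by a unit times $2^r$, where $r=v_2(8m)$. We now apply lemma~\ref{lem:kw}.

If $a\equiv1,2\bmod4$, we find that $M_a(J)$ is killed by $\eta$. If $a=4m$, we find
\[
M_a(J)/M_a(J)[\eta]=\{x\in I^*\mid2^rx=0\}\,\beta^m,
\]
and each graded piece injects into $\Pi_{a,0}J(F)\subset W\beta^m$. As $c\ge1$, both assertions follow in these cases.

If $a=4m-1$, then $c=r$, and
\[
M_a(J)=M_a(J)[\eta]+\partial(I^*\beta^{m-1}),\qquad\partial(2^rI^*\beta^{m-1})=0.
\]
So the image of $M^j_a(J)$ in $W/2^rW$ is that of $I^j$. Up to an element killed by $\eta$, an element of the kernel is $\partial(x\beta^{m-1})$ with $x\in I^j\cap2^rW$. By (F), $x$ lies in $2^rI^{j-r}$. Hence $\eta^r\partial(x\beta^{m-1})=0$.
\end{proof}

\section{Witt rings in characteristic two}\label{sec:CharTwo}
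In this section $F$ is a separably closed field of characteristic $2$. Let $P:=F\otimes_{F^2}F$, an $F$-algebra through the left factor. Let $\sigma$ exchange the factors and put $d:=1+\sigma$. For $a\in F^\times$ set
\[
\fm a:=a^{-1}\otimes a,\qquad\eps_a:=1+\fm a=a^{-1}da.
\]
These elements are fixed by $\sigma$. We have $(da)^2=0$ and $d(1+a)=da$, so $\eps_a^2=0=\eps_a\eps_{1+a}$. By (F), we obtain a ring homomorphism $W=W(F)\to P$. It is injective, because an anisotropic form is diagonal with entries linearly independent over $F^2$. As in \cite{Kato}, we regard $W$ as a subring of $P$.

The map $d$ is linear over $W$ and over $F^2$, and the $\eps_a$ generate $I$. Recall that $t_1,\ldots,t_n$ are \emph{$2$-independent} if their square-free monomials are linearly independent over $F^2$. In that case $\eps_{t_1}\cdots\eps_{t_n}\neq0$.

We use a form of the Cartier operator. Choose a basis $(e_\alpha)$ of $F$ over $F^2$, and define the additive map $C:P\to P$ by
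\[
C\Bigl(\sum c_{\alpha\beta}^2\,e_\alpha\otimes e_\beta\Bigr):=\sum c_{\alpha\alpha}\otimes e_\alpha.
\]
Then $C\circ d=0$, $C(u^2x)=uC(x)$ and $C(a\otimes a)=1\otimes a$. Since $\fm a=a^{-2}(a\otimes a)$, we get
\begin{equation}\label{eqn:Cartier}
C(u^2y)=uy\quad\text{for }u\in F,\ y\in W.
\end{equation}

\begin{lem}\label{lem:Moore}
Let $\theta_1,\ldots,\theta_n\in\bar\F_2$ be linearly independent over $\F_2$. If $y_i\in W$ and $\sum_i\theta_iy_i=0$, then all $y_i$ are zero.
\end{lem}

\begin{proof}
By \eqref{eqn:Cartier}, $\sum_i\theta_i^{1/2^j}y_i=0$ for $0\le j<n$. The Moore matrix $(\theta_i^{1/2^j})$ is invertible.
\end{proof}

Fix $t\in F\setminus F^2$, and put
\[
L:=F^2+tF^2,\qquad \Gamma:=\{c\in F\mid c^2+c\in tF^2\}\subset L.
\]
For $c\in\Gamma\setminus\{0\}$ we have $dc=d(c^2+c)=(c^2+c)\eps_t$, so $c\eps_t=\eps_c+\eps_t$. Thus $\Gamma\eps_t\subset W$. For $u\in F$, let $c(u)\in\Gamma$ be a root of $c^2+c=tu^2$. It is unique up to adding $1$.

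\begin{lem}\label{lem:Sum}
$L=\Gamma+t\Gamma$.
\end{lem}

\begin{proof}
Take $\lambda=u^2+tv^2$. Let $b$ be a root of the separable equation $(1+t)b^2+b=t^{-1}(u+\lambda)^2$, and put $a:=\lambda+tb$. Then $b^2+b=t^{-1}(u+a)^2$, so $b\in\Gamma$. Substituting $tb=tb^2+(u+a)^2$ in the definition of $a$ gives $a=a^2+t(v+b)^2$, so $a\in\Gamma$.
\end{proof}

\begin{lem}\label{lem:Gamma}
There is a $W$-linear map $\gamma:P\to W/\eps_tW$ with $\gamma(u)=c(u)\eps_t$ for $u\in F$. If $\gamma(x)=0$, then $\eps_tx=0$.
\end{lem}

\begin{proof}
As $u\otimes v=uv\fm v$, we put $\gamma(u\otimes v):=c(uv)\eps_t\fm v$, read as zero for $v=0$. This expression is $F^2$-balanced, additive in $u$, and compatible with multiplication by each $\fm a$. It remains to check additivity in $v$.

After multiplying by a suitable $\fm v$, it suffices to treat the two values $1$ and $a\neq0,1$. Put $c_1=c(ua)$ and $c_2=c(u)$. We must show that $\eps_tW$ contains
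\[
\eps_t\bigl(c_2+c_1\fm a+(c_1+c_2)\fm{1+a}\bigr)=g\,\eps_t\eps_a,\qquad\text{where }g:=\frac{c_1+ac_2}{1+a}.
\]
We may assume $g\ne0$. From $c_1^2+c_1=a^2(c_2^2+c_2)$ we obtain $g^2+g=a\lambda$, with $\lambda=(c_1+c_2)/(1+a)^2\in L$. Since $\eps_t\,d\lambda=0$, it follows that
\[
\eps_t\,dg=\eps_t\,\lambda\,da=(g^2+g)\eps_t\eps_a.
\]
Dividing by $g$ gives $g\eps_t\eps_a=\eps_t(\eps_g+\eps_a)$, as required.

For the last assertion, take $y\in W$ and either root $c=c(u)$. Then
\[
t^{-1}c\,\eps_ty=d(c^2t^{-1}y)+u^2\eps_ty,
\]
so $C(t^{-1}c\,\eps_ty)=u\eps_ty$ by \eqref{eqn:Cartier}. The case $u=0$, $c=1$ shows that $w\mapsto C(t^{-1}w)$ is defined on $W/\eps_tW$. The general case shows that it sends $\gamma(x)$ to $\eps_tx$.
\end{proof}

The next lemma expresses multiplication by any $\eps_a$ in terms of scalars and a single $\eps_\tau$.

\begin{lem}\label{lem:Gadget}
Let $a,\tau$ be $2$-independent, put $b=a+\tau$, and take $y,y'\in W$. Consider the equations
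\begin{equation}\label{eqn:Gadget}
ay'=(1+a)y_1,\qquad by_2=(1+b)y_3,\qquad ay'+by_2=\tau\eps_\tau y.
\end{equation}
If $y'=\eps_ay$, they have a solution $y_1,y_2,y_3\in W$. If they have a solution in $W$, then $\eps_\tau y'=\eps_\tau\eps_ay$.
\end{lem}

\begin{proof}
For the first assertion, take $(y_1,y_2,y_3)=(\eps_{1+a}y,\ \eps_by,\ \eps_{1+b}y)$.

Conversely, applying $d$ to the first equation gives $da\cdot y'=da\cdot y_1$. Multiplying that equation by $da$ then gives $da\cdot y'=0$. In the same way $db\cdot y_2=0$. Multiplying the third equation by $db=da+d\tau$ now gives $a\,d\tau\cdot y'=da\,d\tau\cdot y$.
\end{proof}

\section{A principal ideal that is not closed}\label{sec:Ideal}
We keep the notation of \S\ref{sec:CharTwo}. Put $m:=50$ and $N:=m^2/2=1250$. Fix $\theta_1,\ldots,\theta_N\in\bar\F_2$, linearly independent over $\F_2$.

\begin{Def}
A \emph{system} over $F$ is a pair $\Sigma=(\tau,Q)$, where $\tau\in F^\times$ and $Q$ is an $N\times(N+1)$ matrix with entries in $F+F\eps_\tau$. For $w\in W$, a \emph{$w$-solution} is a vector $z=(z_0,\ldots,z_N)\in W^{N+1}$ with $z_0=w$ and $Qz=0$. The system has \emph{depth $\ge n$} if there is a $z\in W^{N+1}$ with $z_0=1$ and $Qz\in(I^nP)^N$.
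\end{Def}

Every system has depth $\ge0$. We first pass from a system to equations with coefficients in $W$.

\begin{lem}\label{lem:Linear}
Let $\Sigma=(\tau,Q)$ be a system and $t\in F\setminus F^2$. There is an $N\times(2N+1)$ matrix $R$, with entries in $\eps_t(\Gamma+\Gamma\eps_\tau)\subset W$, having the following properties.

1. If $\Sigma$ has depth $\ge n$, there is a $z\in W^{2N+1}$ with $z_0=1$ and $Rz\in(I^n)^N$.

2. If $z\in W^{2N+1}$ and $Rz=0$, then $\Sigma$ has an $\eps_tz_0$-solution.
\end{lem}

\begin{proof}
Replace each entry $u+v\eps_\tau$ of $Q$ by $\eps_t(c(u)+c(v)\eps_\tau)$, which represents its image under $\gamma$. Then append $\eps_t$ times the $N\times N$ identity matrix. Part (1) holds because $\gamma$ is $W$-linear. In (2), the vector $z'=(z_0,\ldots,z_N)$ satisfies $\gamma(Qz')=0$. So $Q(\eps_tz')=0$, by lemma~\ref{lem:Gamma}.
\end{proof}

The main step increases the depth of a system without increasing its size.

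\begin{prop}\label{prop:Compress}
Let $\Sigma=(\tau,Q)$ be a system, and suppose that $\tau,\tau',t,t_1,\ldots,t_m$ are $2$-independent. Put $e=\eps_{t_1}\cdots\eps_{t_m}$. There is a system $\Sigma'=(\tau',Q')$ with the following properties.

1. If $\Sigma$ has depth $\ge n$, then $\Sigma'$ has depth $\ge n+m$.

2. If $\Sigma'$ has a $w$-solution, then $\Sigma$ has an $\eps_t\eps_{\tau'}ew$-solution.
\end{prop}

\begin{proof}
Take $R$ from lemma~\ref{lem:Linear} and put $\lambda_j:=\sum_i\theta_iR_{ij}$, for $0\le j\le 2N$. As $\theta_i\in F^2$, we have $\lambda_j\in\eps_t(L+L\eps_\tau)$. By lemma~\ref{lem:Moore},
\begin{equation}\label{eqn:Single}
Rz=0\iff\sum_j\lambda_jz_j=0\qquad\text{for }z\in W^{2N+1}.
\end{equation}
Relabel the indices $j=1,\ldots,2N$ by pairs $(i,l)$ with $1\le i,l\le m$. By lemma~\ref{lem:Sum} we may write
\[
\lambda_{il}=a_{il}+tb_{il},\qquad a_{il},b_{il}\in\eps_t(\Gamma+\Gamma\eps_\tau)\subset W.
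\]
Consider the following $2m+1$ equations in unknowns $y_0,\ldots,y_m,A_i,B_i\in W$:
\begin{equation}\label{eqn:Packed}
\begin{gathered}
A_i=\sum_{l=1}^ma_{il}y_l,\qquad B_i=\sum_{l=1}^mb_{il}y_l\qquad(1\le i\le m),\\
\lambda_0ey_0+\sum_{i=1}^m(\eps_{t_i}A_i+t\,\eps_{t_i}B_i)=0.
\end{gathered}
\end{equation}
If the first $2m$ equations hold, the left side of the last one equals
\begin{equation}\label{eqn:Error}
\lambda_0\cdot ey_0+\sum_{i,l}\lambda_{il}\cdot\eps_{t_i}y_l.
\end{equation}

Introduce new unknowns for the $4m$ products $\eps_ty_l$, $\eps_\tau\eps_ty_l$, $\eps_{t_i}A_i$, $\eps_{t_i}B_i$, and for the $m+2$ successive partial products in $\eps_\tau\eps_t\eps_{t_m}\cdots\eps_{t_1}y_0$. In these unknowns, the equations \eqref{eqn:Packed} have coefficients in $F$. The new unknowns are defined by $5m+2$ equations of the form $y'=\eps_ay$, with $a\in\{\tau,t,t_1,\ldots,t_m\}$. Replace each of these by the three equations \eqref{eqn:Gadget} for the pair $(a,\tau')$, using three further unknowns each time.

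We obtain $17m+7\le N$ equations with coefficients in $F+F\eps_{\tau'}$. The unknowns are $y_0$ and $23m+8\le N$ others. Padding with zeros gives the system $\Sigma'$, with $y_0$ as its zeroth unknown.

For (1), take $z$ as in lemma~\ref{lem:Linear}(1), and put
\[
y_0:=1,\qquad y_l:=\sum_iz_{il}\prod_{i'\neq i}\eps_{t_{i'}}.
\]
Then $\eps_{t_i}y_l=ez_{il}$. Define $A_i$, $B_i$ and the products by their formulas; they all lie in $W$. Choose the remaining unknowns by lemma~\ref{lem:Gadget}. Every equation of $\Sigma'$ then holds, except possibly the last one of \eqref{eqn:Packed}. By \eqref{eqn:Error}, its left side is $e\sum_i\theta_i(Rz)_i$, which lies in $I^{n+m}P$.

For (2), multiply a $w$-solution of $\Sigma'$ by $\eps_{\tau'}$. By lemma~\ref{lem:Gadget}, the result satisfies all the equations $y'=\eps_ay$. So it solves \eqref{eqn:Packed}, with $y_0=\eps_{\tau'}w$. By \eqref{eqn:Error} and \eqref{eqn:Single}, the vector $z_0=ey_0$, $z_{il}=\eps_{t_i}y_l$ satisfies $Rz=0$. Now apply lemma~\ref{lem:Linear}(2).
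\end{proof}

We call $\Sigma'$ a \emph{compression} of $\Sigma$. It is obtained from the given data by a fixed finite sequence of field operations and choices of roots of quadratic equations, and any choice of roots is allowed. Hence an ultraproduct of compressions is a compression.

\begin{thm}\label{thm:CharTwo}
There are a separably closed field $F$ of characteristic two and $\psi,x\in W(F)$ such that $x\notin\psi W(F)$, but $x\in\psi W(F)+I(F)^n$ for all $n$.
\end{thm}

\begin{proof}
Let $F_0$ be a separable closure of a rational function field over $\F_2$ in countably many variables. These variables are $2$-independent in $F_0$. We name them
\[
t,\quad u_1,\ldots,u_N,\quad v_1,\ldots,v_{2N},\qquad\text{and}\qquad\tau_n,\ t_n,\ t_{n,1},\ldots,t_{n,m}\quad(n\ge0).
\]
Put $e_u=\prod_i\eps_{u_i}$, $e_v=\prod_j\eps_{v_j}$ and $w=\eps_te_ue_v$.

For each $s\ge1$, let $\Sigma^s_s$ be the system over $F_0$ with parameter $\tau_s$ whose only non-trivial equation is $z_0=0$. For $n=s-1,\ldots,0$, let $\Sigma^s_n$ be a compression of $\Sigma^s_{n+1}$, formed with the variables $\tau_n,t_n,t_{n,i}$. If $\Sigma^s_0$ had a $w$-solution, then by proposition~\ref{prop:Compress}(2) a product of the $\eps$'s of distinct variables would vanish. So it has none.

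Let $F$ be the ultrapower of $F_0$ for a non-principal ultrafilter on the set of indices $s$. It is separably closed, and the variables remain $2$-independent in $F$. Let $\Sigma_n$ be the ultraproduct of the $\Sigma_n^s$. Then $\Sigma_n$ is a compression of $\Sigma_{n+1}$ for every $n$. By proposition~\ref{prop:Compress}(1), $\Sigma_0$ has depth $\ge n$ for all $n$.

On the other hand, $\Sigma_0$ has no $w$-solution. Indeed, the entries of a solution are finite sums of elements $\fm a$. Each of the required identities in $F\otimes_{F^2}F$ follows from finitely many defining relations of the tensor product. So a solution is witnessed by finitely many polynomial equations in $F$, and it would give a $w$-solution of $\Sigma_0^s$ for almost all $s$.

Apply lemma~\ref{lem:Linear} to $\Sigma_0$ and $t$, and put
\[
\psi:=\sum_{i=1}^N\sum_{j=1}^{2N}R_{ij}\eps_{u_i}\eps_{v_j},\qquad x:=e_v\sum_{i=1}^NR_{i0}\eps_{u_i}.
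\]
Given $n$, take $z$ as in lemma~\ref{lem:Linear}(1) and let $y=\sum_{j\ge1}z_j\prod_{j'\ne j}\eps_{v_{j'}}$. Then $\psi y+x=e_v\sum_i\eps_{u_i}(Rz)_i$ lies in $I^n$.

Suppose that $\psi y=x$ for some $y\in W$. Multiply by $\prod_{i'\neq i}\eps_{u_{i'}}$, for each $i$. We find $Rz=0$, where $z_0=e_ue_v$ and $z_j=e_u\eps_{v_j}y$. By lemma~\ref{lem:Linear}(2), $\Sigma_0$ has a $w$-solution, a contradiction.
\end{proof}

\begin{cor}\label{cor:CharZero}
There are a field $K\supset\C$ and $\psi\in W(K)$ such that the module $M=W(K)/\psi W(K)$ has $\bigcap_nI(K)^nM\neq0$.
\end{cor}

\begin{proof}
Let $F$ be the field of theorem~\ref{thm:CharTwo}. An isomorphism $\C\cong\bar\Q_2$ gives $\C$ a valuation with value group $\Q$ and residue field $\bar\F_2$. Extend it to a henselian valued field $K$ with value group $\Q$ and residue field $F((\varpi))$. This is done by Gauss extensions and by lifting minimal polynomials, followed by henselization. Lift $\varpi$ to $K$, and let $\sO\subset K$ be the preimage of $F[[\varpi]]$. Then $\sO$ is a henselian valuation ring with maximal ideal $\varpi\sO$ and residue field $F$.

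Every element of $K^\times$ is a square times $u$ or $\varpi u$, with $u\in\sO^\times$. Sending both to $\bar u$ defines a surjection $K^\times\to F^\times/F^{\times2}$. Its kernel $D$ is generated by the squares, $\varpi$ and $1+\varpi\sO$.

Consider the binary Pfister form $\phi=X^2+\varpi XY+\varpi Y^2$. At a non-zero vector, its value lies in $X^2(1+\varpi\sO)$ if $Y\in X\sO$, and in $\varpi Y^2(1+\varpi\sO)$ otherwise. It represents $\varpi$. It also represents all of $1+\varpi\sO$, since $Y\mapsto Y+Y^2$ is surjective on $\sO$ by Hensel's lemma. So $\phi$ is anisotropic, and its group of values is $D$.

By (F), $W(K)/\operatorname{ann}(\phi)$ is the quotient of $\Z[F^\times/F^{\times2}]$ by the images of the relations for $W(K)$. The relation $1+\fm{-1}$ maps to $2$. If $a$ and $1-a$ are units, then $(1-\fm a)(1-\fm{1-a})$ maps to the same relation for $\bar a$. If $a$ or $1-a$ lies in $\varpi\sO$, it maps to zero. If $a\notin\sO$, then $(1-a)/a\in D$, and it maps to a multiple of $2$. Therefore
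\[
\phi W(K)\cong W(K)/\operatorname{ann}(\phi)\cong W(F),
\]
and $I(K)^n$ maps onto $I(F)^n$.

Lift the elements of theorem~\ref{thm:CharTwo} to $\tilde\psi,\tilde x\in W(K)$. Then $\phi\tilde x$ lies in $\phi\tilde\psi W(K)+I(K)^n$ for all $n$, but not in $\phi\tilde\psi W(K)$. So $\phi\tilde\psi$ is the required form.
\end{proof}

\section{Conclusion}\label{sec:Conclusion}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By (A), $\Pi_{b,n+1}(\mS_k/\eta)=0$ for $b\le0$ and $n\ge0$. Since $f_0\mS_k=\mS_k$, lemma~\ref{lem:EtaAdic} and induction give $F^n_\Tate\Pi_{0,p}\mS_k=\eta^n\underline K^{MW}_{n-p}$. On a field, and for $i,j\ge0$, we have
\[
K^{MW}_{i+j}=K^{MW}_iK^{MW}_j,\qquad K^{MW}_{-i}=\eta^iK^{MW}_0,\qquad\eta^iK^{MW}_i=I^i\subset\GW.
\]
These identities give \eqref{eqn:Levine}, which proves (1).

For (2), suppose $n>3a/2$. By corollary~\ref{cor:Periodic} and \eqref{eqn:Rees}, $\Pi_{a,p}f_n\mS_k(F)$ maps onto $M_a^{n-p}(J)$. By proposition~\ref{prop:Periodic}, its image in $\Pi_{a,p}J(F)$ is $G^{n-p}_a(F)$.

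Now put $c=v_2(2a+2)$ and suppose $n-c>3(a+1)/2$. Take $y\in\Pi_{a,p}f_n\mS_k(F)$ with zero image in $\Pi_{a,p}J(F)$. By proposition~\ref{prop:Periodic}, $y$ maps to zero in $\Pi_{a,p}f_{n-c}J(F)$. This group equals $\Pi_{a,p}f_{n-c}\mS_k(F)$, by corollary~\ref{cor:Periodic}. So $y$ maps to zero in $\Pi_{a,p}\mS_k(F)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:eta}]
The identity follows from proposition~\ref{prop:Vanishing} and lemma~\ref{lem:EtaAdic}.

For sharpness, take $k=\C$, $a=4i+1$, $n=6i+1$ and $p=n+1$. The left side of the identity is all of $\Pi_{a,p}\mS_\C$. The right side is killed by $2$, because $2\eta=0$. So it suffices to show that $\Pi_{a,p}\mS_\C(\C)$ is non-zero at the prime $3$.

Localize at $3$. Then $\mS_\C$ is a summand of $\mS_\C/\eta$, so $f_{p+1}\mS_\C$ is $a$-connected, by proposition~\ref{prop:Vanishing} and (B). The formula for the slices of the sphere \cite[\S2]{RSO} now gives
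\[
\Pi_{a,p}\mS_\C(\C)=\Pi_{a,p}s_p\mS_\C(\C)=\Ext^{2i+1,12i+4}_{BP_*BP}(BP_*,BP_*).
\]
This group contains $\alpha_1\beta_1^i$. That class is non-zero, since it maps to $\pm h_{1,0}b_{1,0}^i$ in the cohomology $\Lambda(h_{1,0})\otimes\F_3[b_{1,0}]$ of the quotient Hopf algebra $\F_3[t_1]/(t_1^3)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:counter}]
Take $K$ and $\psi=\fm{a_0,\ldots,a_s}$ from corollary~\ref{cor:CharZero}. Let $Y=(\P^1_K)^3$, and consider the map
\[
\P^1\to Y,\quad z\mapsto\bigl(f(z),\,z^2,\,(z-1)^2\bigr),\qquad f(z):=a_0z+\sum_{i=1}^s\frac{a_i}{z-i}.
\]
The last two coordinates embed $\A^1$ in $\A^2$ and send $\infty$ to $(\infty,\infty)$, and $f$ is unramified at $\infty$. So the map is a closed immersion. Let $Z$ be its image, $X$ the blow-up along $Z$, and $U=Y\setminus Z$. We omit $\Sigma^\infty_T$ from the notation.

The quotient $X/U$ is the Thom space of $\sO(-1)$ on the exceptional divisor. Over an open subset $V\subset Z$ that trivializes the normal bundle, this Thom space is the smash product of $V_+$ with the cone of the Hopf map $\A^2\setminus0\to\P^1$. By Mayer--Vietoris,
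\begin{equation}\label{eqn:Blowup}
X_+[\eta^{-1}]\cong U_+[\eta^{-1}].
\end{equation}

A line bundle and its dual have isomorphic Thom spectra over the base, since the complements of their zero sections are isomorphic. Together with the exact sequences
\[
0\to\sO\to\sO(1)^2\to T_{\P^1}\to0,\qquad0\to\sO(-1)\to\sO^2\to\sO(1)\to0,
\]
this shows that the Thom spectrum of $T_Y$ in $\SH(Y)$ is $T^{\wedge3}$. Let $g:Y\to\Spec K$ be the structure map. Duality for smooth proper maps \cite[\S2.4]{CD} then gives $g_\#\cong\Sigma^3_Tg_*$. Applying this to the localization triangle for $Z\subset Y$, we obtain
\begin{equation}\label{eqn:Dual}
U_+\cong\Sigma^3_T(Y/Z)^\vee.
\end{equation}

Use $\infty$ as base point. Stably $Y=T^{\oplus3}\oplus(T^{\wedge2})^{\oplus3}\oplus T^{\wedge3}$. The components of $Z=T\to Y$ in $T^{\wedge2}$ and $T^{\wedge3}$ vanish, by (A). The other three are the $\A^1$-degrees of the coordinates. Such a degree is the sum of the local degrees in a fiber, and the local degree at a simple rational point is the class of the derivative \cite{KW}. Since $-1$ is a square, summing over the poles of $f$ gives $\psi$. The other two coordinates have degree $h$, which vanishes after inverting $\eta$.

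Thus $\Sigma_T(J/\psi)$ is a summand of $(Y/Z)[\eta^{-1}]$. The dual of $J/\psi$ over $J$ is $\Sigma^{-1}J/\psi$. By \eqref{eqn:Blowup} and \eqref{eqn:Dual}, $\Sigma(J/\psi)$ is a summand of $X_+[\eta^{-1}]$.

Take $p\ge4$. Corollary~\ref{cor:Periodic}, with $n=p$, gives $\Pi_{1,p}X_+=\Pi_{1,p}X_+[\eta^{-1}]$. So $M=W(K)/\psi W(K)$ is a $\GW(K)$-submodule of $\Pi_{1,p}X_+(K)$. For $n\geq1$ we have
\[
I^nM=K^{MW}_n(K)\cdot\eta^nM\subset K_n^{MW}(K)\cdot\Pi_{1,p+n}X_+(K)\subset F^{p+n}_\Tate\Pi_{1,p}X_+(K),
\]
because $\Pi_{1,p+n}X_+=\Pi_{1,p+n}f_{p+n}X_+$. The intersection of the filtration therefore contains $\bigcap_nI^nM\neq0$.
\end{proof}

\section{Epilog: Remaining questions}\label{sec:Epilog}
The classes $\alpha_1\beta_1^i$ show that the slope $3/2$ in the isomorphism range of theorem~\ref{thm:main}(2) cannot be lowered. We have not determined whether the term $v_2(2a+2)$ can be replaced by a constant. In characteristic two, theorem~\ref{thm:eta} holds, but we have given a closed formula only for the zeroth stem.

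By \cite{LevineConv}, the field $K$ of theorem~\ref{thm:counter} must have infinite cohomological dimension. Our construction needs a valuation of residue characteristic two, so it leaves open the convergence conjecture over arbitrary fields of odd characteristic.

\end{document}
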